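\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Cauchy problem for relativistic membranes with a free edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decide whether the Cauchy problem is well posed for open relativistic membranes, that is, for time-like minimal submanifolds of the Minkowski space whose free edge moves with the speed of light. For the open string the problem reduces to the linear wave equation. For membranes of any dimension $p\geq 2$ and any codimension we prove that it is ill posed. Solutions are unique, but a generic $C^\infty$ initial datum has no classical solution on any time interval. The exact threshold is the Gevrey index $2$: every datum of Gevrey class $2$ has a smooth solution, while for every $s>2$ the data without a solution are dense in the Gevrey class $s$. The edge is treated as a physical vacuum boundary, by the device which T. Makino used for the surface of a relativistic star.
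\end{abstract}

{\it Key Words and Phrases.} Relativistic membranes, Time-like minimal surfaces, Free boundary, Physical vacuum, Ill-posedness, Gevrey classes

{\it 2020 Mathematics Subject Classification Numbers.} 35L80, 35R25, 35R35, 53C42, 83E30

\section{Introduction}

The local theory of time-like minimal surfaces in the Minkowski space has recently been brought down to low regularity by A. Ai, M. Ifrim and D. Tataru \cite{AIT}. Such a surface is the history of a relativistic membrane. For closed membranes local well-posedness is known from \cite{Milbredt} and \cite{AAR}. All these theorems need a non-degenerate induced metric, which means that the normal velocity $V$ stays below the speed of light $1$.

A membrane with a free edge never meets this hypothesis, because the natural boundary condition forces $|V|=1$ on the edge. When the dimension $p$ of the membrane is $1$, this is the open string, and the conformal gauge reduces its motion to the linear wave equation with the Neumann condition \cite{GGRT}. Membranes with $p\geq2$ have been studied as the next model since \cite{CollinsT}. For those with an edge there are rigidly rotating solutions \cite{KikkawaY} and a formal theory of the boundary conditions \cite{CapovillaG}. We know of no general theorem on existence, uniqueness or non-existence for their Cauchy problem.

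A similar degeneration occurs at the surface of a gaseous star. T. Makino \cite{Makino} fixes that surface by the mass coordinate and arrives at the operator
\begin{equation}\label{model}
r\frac{d^2}{dr^2}+\frac N2\frac{d}{dr},\qquad N=\frac{2\gamma}{\gamma-1},
\end{equation}
where $r$ is the depth and $\gamma$ is the adiabatic exponent. This is the radial Laplacian of $\R^N$ in the variable $z=2\sqrt r$. He can therefore treat the surface like the center of the star, with functions smooth in $r$ and no boundary condition. We shall see that the edge of a membrane has this structure with $N=1$. Formally $\gamma=-1$, in agreement with the relation between membranes and the Chaplygin gas found in \cite{BordemannH}.

For $\gamma>1$ the physical vacuum problem is well posed also without symmetry \cite{CoutandS,JangM,DIT}. The purpose of this article is to show that the membrane behaves in the opposite way, and to find the exact regularity at which it becomes solvable. Solutions are unique (Theorem 1). They do not exist for generic smooth data, nor for a dense set of data in any Gevrey class $s>2$ (Theorem 2). They exist for all data of Gevrey class $2$ (Theorem 3).

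The mechanism is a Rayleigh--Taylor instability of the edge. For incompressible fluids that instability is known to destroy continuous dependence on the data \cite{Ebin,HaoL}. To exclude solutions altogether we need an estimate for the difference of two arbitrary solutions of the ill-posed problem. It is obtained in Sections 5 and 6. The classical tools which enter are credited where they are used.

\section{Evolution equations of an open membrane}

Throughout we assume\\

(A0)\hspace{8mm}{\bf $\Sigma$ is a compact oriented real-analytic $p$-dimensional submanifold of some $\R^\ell$, with non-empty analytic boundary, and $2\leq p<n$.}\\

The manifold $\Sigma$ only carries the labels of the points. We write $D$ for the differential on $\Sigma$, measure it by a fixed Riemannian metric, and sum over repeated indices.

A motion is a family of immersions $X(t,\cdot):\Sigma\to\R^n$. Put
$$g_{ab}=\partial_aX\cdot\partial_bX,\qquad X_t=V-b^a\partial_aX,\qquad V\cdot\partial_aX=0,$$
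and suppose $|V|<1$ in the interior of $\Sigma$. Let $G$ be the metric induced by $\mathbf X=(t,X)$ from the Minkowski space $\R^{1+n}$. The Nambu--Goto action $-\iint\sqrt{-\det G}\,dxdt$ gives the equation
\begin{equation}\label{NG}
\partial_\alpha\big(\sqrt{-\det G}\,G^{\alpha\beta}\partial_\beta\mathbf X\big)=0
\end{equation}
and the free edge condition
\begin{equation}\label{free}
\sqrt{-\det G}\,G^{\alpha\beta}\nu_\alpha\partial_\beta\mathbf X\to0\quad\mbox{at }\partial\Sigma,
\end{equation}
where $\nu$ is the conormal. The vectors $\partial_\beta\mathbf X$ are linearly independent, so (\ref{free}) cannot hold at a point where $G$ is non-degenerate. Since $-\det G=(1-|V|^2)\det g$, we get $|V|=1$ on $\partial\Sigma$.

In terms of the energy density $\rho=\sqrt{\det g/(1-|V|^2)}$ we have
$$\sqrt{-\det G}\,G^{-1}=-\rho\,(\partial_t+b)\otimes(\partial_t+b)+\rho^{-1}(\det g)g^{ab}\partial_a\otimes\partial_b .$$
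The time component of (\ref{NG}) is therefore
\begin{equation}\label{cont}
\partial_t\rho+\partial_a(\rho b^a)=0 .
\end{equation}
We use the customary co-moving labels, for which $b=0$; cf.\ \cite{Hoppe}. Then $\rho$ is independent of $t$, and the measure $d\mu=\rho\,dx$ takes the place of the mass of a star. Put
$$W(F)=\frac12\det(F^TF)$$
for $n\times p$ matrices $F$. The remaining equations become
\begin{equation}\label{E}
\rho X_{tt}=\partial_a\Big(\rho^{-1}\frac{\partial W}{\partial F_a}(DX)\Big)
=\partial_a\big(\rho^{-1}(\det g)g^{ab}\partial_bX\big),
\end{equation}
with the constraints
\begin{equation}\label{C}
X_t\cdot\partial_aX=0,\qquad |X_t|^2+\rho^{-2}\det g=1 .
\end{equation}

\section{Initial configurations}

A {\it datum} is a pair $(X_0,V_0)\in C^\infty(\Sigma;\R^n)^2$ which satisfies\\

(A1)\hspace{8mm}{\bf $X_0$ is an immersion and $V_0$ is normal to it. The function $w=1-|V_0|^2$ is positive in the interior, and $w=0$, $Dw\neq0$ on $\partial\Sigma$.}\\

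Only the condition $Dw\ne0$ is not forced by Section 2. It is the physical vacuum condition. If it fails on an open piece of the edge, then the total energy $\mu(\Sigma)$ is infinite.

Let $\mathfrak D$ be the set of data with the $C^\infty$ topology. It is open in the closed subset $\{V_0\cdot DX_0=0,\ w|_{\partial\Sigma}=0\}$ of a Fr\'echet space, so it is a Baire space. Each datum determines $\rho=\sqrt{\det g|_{t=0}/w}$ and a finite measure $\mu$.

For example, the flat unit ball in $\R^{p+1}$ with normal speed $|x|^2$ is a datum. Another comes from the rigid rotation $X=(x_1e^{it},\dots,x_pe^{it})$, $|x|\leq1$, in $\mathbb C^p$, which solves (\ref{E})(\ref{C}) with $w=1-|x|^2$; cf.\ \cite{KikkawaY}.

A function is of Gevrey class $G^s$ if $|\partial^\alpha f|\leq C^{|\alpha|+1}(|\alpha|!)^s$ up to the boundary in a fixed finite analytic atlas. We call $C$ a Gevrey constant of $f$. For $s>1$ the class contains cut-off functions and is stable under products and compositions.

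\begin{Definition}
A solution on $[0,T]$ with the datum $(X_0,V_0)$ is a family of immersions $X$ such that
$$X\in C^{1,\vartheta}([0,T]\times\Sigma)\ \mbox{ for some }\vartheta>0,\qquad DX_t\in L^\infty,$$
$(X,X_t)|_{t=0}=(X_0,V_0)$, the constraints (\ref{C}) hold, and (\ref{E}) holds in the interior in the sense of distributions.
\end{Definition}

The flux in (\ref{E}) is $O(w^{1/2})$, so (\ref{free}) holds automatically. The next statement shows that non-existence in this class is not an effect of the choice of labels.

\begin{Proposition}
Let a motion of class $C^3([0,T]\times\Sigma)$, with arbitrary labels, satisfy (\ref{NG})(\ref{free}), and let $(X,V)|_{t=0}\in\mathfrak D$. After a decrease of $T$ and a change of labels which is the identity at $t=0$, it is a solution in the sense of Definition 1.
\end{Proposition}

Proof. The function $f=1-|V|^2$ vanishes on $\partial\Sigma$, and $Df\neq0$ there for small $t$. By (\ref{cont}),
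$$(\partial_t+b)f=f\big((\partial_t+b)\log\det g+2\partial_ab^a\big).$$
Hence $bf=0$ on $\partial\Sigma$, that is, the $C^2$ vector field $b$ is tangent to $\partial\Sigma$. Composition with its flow gives a $C^2$ motion with $b=0$. $\square$\\

Let $F_0$ be the matrix of the inclusion $\R^p\to\R^p\times\R^{n-p}$.

\begin{Proposition}
Fix a datum. Each interior point is the origin of a chart with $\rho=1$. Each boundary point is the origin of a chart $x=(y,r)$, $y\in\R^{p-1}$, $r\geq0$, with
$$\rho=r^{-1/2};$$
its coordinate functions are of class $G^s$ if the datum is. We call these charts adapted. Given a $C^1$ immersion $X_*$, we can achieve
\begin{equation}\label{norm}
DX_*(0)=\lambda F_0,\qquad\lambda>0,
\end{equation}
by a linear change to another adapted chart and an orthogonal transformation of $\R^n$.
\end{Proposition}

Proof. At an interior point, replace $x_p$ by $\int\rho\,dx_p$. In an analytic boundary chart $(y,r')$ we have $\rho=r'^{-1/2}f(y,r')$ with smooth $f>0$, and we put
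$$r=\frac{r'}4\Big(\int_0^1\sigma^{-1/2}f(y,\sigma r')\,d\sigma\Big)^2 .$$
The linear map $(y,r)\mapsto(Ly+rh,ar)$ preserves $r^{-1/2}dx$ if $a^{1/2}|\det L|=1$. We choose $h$ to make $\partial_rX_*(0)$ orthogonal to $\partial_yX_*(0)$, and $L$ to make the tangential part of the metric a multiple of the identity. Since $p\geq2$, one scaling parameter is left, and it equalizes the two lengths. At an interior point a map of determinant $\pm1$ does the same. $\square$\\

In an adapted boundary chart, (\ref{E}) reads
$$X_{tt}=r\,\partial_a\frac{\partial W}{\partial F_a}(DX)+\frac12\frac{\partial W}{\partial F_p}(DX).$$
This is the structure (\ref{model}) with $N=1$.

\section{Equations for perturbations}

Fix a datum, and with it $w$ and $\mu$. Let $\mathfrak X=L^2(\Sigma,\mu;\R^n)$, with the inner product $(\cdot|\cdot)$ and the norm $\|\cdot\|$, and let $\mathfrak X^1$ be the space defined by
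$$\|u\|_1^2=\|u\|^2+\|w^{1/2}Du\|^2<\infty .$$
These are the analogues of the spaces of \cite[Section 8]{Makino}. With $z=2\sqrt r$, this norm squared is equivalent near the edge to $\int(|u|^2+|\partial_zu|^2+z^2|\partial_yu|^2)\,dydz$. A smooth even function of $z$ is a smooth function of $z^2$ \cite{Whitney}. So even reflection, followed by mollification first in $y$ and then in $z$, shows that $C^\infty(\Sigma)$ is dense in $\mathfrak X^1$.

For a $C^1$ map $Z$ we define a bounded symmetric form on $\mathfrak X^1$ by
$$a[Z](u,v)=\int_\Sigma\rho^{-2}W''(DZ)[Du,Dv]\,d\mu .$$
The integrand does not depend on the chart. We write $du\wedge dZ=\sum_idu^i\wedge dZ^i$, where $d$ is the exterior derivative on $\Sigma$.

\begin{Proposition}
Let $X,\tilde X$ be solutions with the same measure $\mu$. Put
$$\xi=\tilde X-X,\qquad\bar X=\frac12(X+\tilde X),\qquad a_t=\int_0^1a[X(t)+\sigma\xi(t)]\,d\sigma .$$
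Then $\xi,\xi_t\in L^\infty(0,T;\mathfrak X^1)$, the form $a_t$ is Lipschitz continuous in $t$, and
\begin{gather}
\frac{d^2}{dt^2}(\xi|u)+a_t(\xi,u)=0\qquad(u\in\mathfrak X^1),\label{P1}\\
\partial_t(d\xi\wedge d\bar X)=2\,d\xi\wedge d\bar X_t .\label{P2}
\end{gather}
\end{Proposition}

Proof. The regularity follows from $DX_t,D\tilde X_t\in L^\infty$. Subtracting the two equations (\ref{E}) gives (\ref{P1}) for smooth $u$ supported in the interior. If a general smooth $u$ is cut off in the layer $r<\delta$, the derivative of the cut-off contributes $O(\delta^{-1}\int_0^\delta r^{1/2}dr)\to0$. So (\ref{P1}) holds for $u\in C^\infty(\Sigma)$, and by density for $u\in\mathfrak X^1$.

The exterior derivative of $X_t\cdot dX=0$ is $dX_t\wedge dX=0$, and the same holds for $\tilde X$. The difference of these identities is $d\xi_t\wedge d\bar X+d\bar X_t\wedge d\xi=0$, which is (\ref{P2}). $\square$\\

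Thus the difference of two solutions satisfies a linear symmetric equation exactly. There is no remainder in which derivatives could be lost.

\section{Analysis of the linearized equation}

We first freeze the coefficients at a point of the edge. Write $u=(\zeta,u^\perp)\in\R^p\times\R^{n-p}$ and $\zeta=(\zeta',\zeta_p)$. From
$$2W(F_0+Du)=\det(I+D\zeta)^2+|Du^\perp|^2+O(|Du|^3)$$
and homogeneity, the frozen form under (\ref{norm}) is $\lambda^{2p-2}q$, where
$$q(u,u)=\int_{r>0}\Big(2(\operatorname{div}\zeta)^2-\partial_a\zeta_b\,\partial_b\zeta_a+|Du^\perp|^2\Big)r^{1/2}dx .$$
On the half-space we use $\|u\|^2=\int|u|^2r^{-1/2}dx$, $[u]^2=\int|Du|^2r^{1/2}dx$ and the corresponding spaces $\mathfrak X,\mathfrak X^1$. We put $|\operatorname{curl}\zeta|^2=\sum_{a<b}(\partial_a\zeta_b-\partial_b\zeta_a)^2$.

Let $\hat u(k,r)$ be the unitary Fourier transform in $y$. Let $\Pi$ act on $\hat u(k,\cdot)$ as the orthogonal projection of $L^2(r^{-1/2}dr;\mathbb C^n)$ onto the line spanned by
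\begin{equation}\label{mode}
e^{-|k|r}\,(ik,-|k|,0).
\end{equation}
It maps real functions to real functions, and its range consists of curl-free fields.

\begin{Proposition}
The reflection $S_0=I-2\Pi$ preserves $\|u\|$ and $[u]$, and for $u,v\in\mathfrak X^1$ we have
\begin{gather}
q(u,S_0u)\geq\frac12[u]^2-\int|\operatorname{curl}\zeta|^2r^{1/2}dx,\label{M1}\\
q(u,\Pi v)=-\frac12\int|k|\,\big(\hat u\,\big|\,\widehat{\Pi v}\big)_{L^2(r^{-1/2}dr)}\,dk .\label{M2}
\end{gather}
\end{Proposition}

Proof. Put $\tilde q(u,u)=q(u,u)+\int|\operatorname{curl}\zeta|^2r^{1/2}dx$. We have
$$|\operatorname{curl}\zeta|^2=|D\zeta|^2-\partial_a\zeta_b\partial_b\zeta_a,\qquad
(\operatorname{div}\zeta)^2-\partial_a\zeta_b\partial_b\zeta_a=\partial_a(\zeta_a\operatorname{div}\zeta-\zeta_b\partial_b\zeta_a).$$
For $u$ smooth up to $r=0$ and of compact support, integration by parts gives
\begin{equation}\label{qt}
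\tilde q(u,u)=[u]^2-2\int\zeta_p\,\operatorname{div}_y\zeta'\;r^{-1/2}dx .
\end{equation}

Fix $k\neq0$ and put $z=2\sqrt r$. On each component $f$ of $\hat u$ the first term of (\ref{qt}) is
$$\int_0^\infty\Big(|\partial_zf|^2+\frac{|k|^2z^2}4|f|^2\Big)dz,$$
while $r^{-1/2}dr=dz$. This is the form of the harmonic oscillator on even functions. Its eigenvalues are $(2j+\frac12)|k|$, $j=0,1,\dots$, and its ground state is $e^{-|k|z^2/4}=e^{-|k|r}$.

The second term of (\ref{qt}) is given by the Hermitian matrix
$$(\zeta',\zeta_p,u^\perp)\mapsto(ik\zeta_p,\,-ik\cdot\zeta',\,0),$$
which does not depend on $r$. Its eigenvalues are $\sigma|k|$ with $\sigma\in\{-1,0,1\}$. The eigenvalue $-|k|$ is simple, with the eigenvector $(ik,-|k|,0)$.

Hence $[\cdot]^2$ and $\tilde q$ are diagonal in one orthonormal basis, with the entries
$$\Big(2j+\frac12\Big)|k|\qquad\mbox{and}\qquad\Big(2j+\frac12+\sigma\Big)|k| .$$
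By density this description is valid on $\mathfrak X^1$. The only negative entry is $-|k|/2$, and it belongs to (\ref{mode}). Since $|2j+\frac12+\sigma|\geq\frac12(2j+\frac12)$, we get $\tilde q(u,S_0u)\geq\frac12[u]^2$, and (\ref{M2}) holds for $\tilde q$. Both assertions for $q$ follow because $\Pi v$ is curl-free. $\square$\\

{\bf Remark.} For a polytropic atmosphere the analogous computation is classical \cite{Lamb}, and (\ref{mode}) is the stable surface gravity wave. Here the pressure is replaced by a tension, and the mode grows like $\exp(\lambda^{p-1}t\sqrt{|k|/2})$. In \cite[Proposition 11]{Makino} the extra first order terms of the linearization vanish at the surface, which makes the Nash--Moser theorem applicable. The last term of (\ref{qt}) is a first order term which does not vanish there. It is absent for the string.\\

Although $\tilde q$ is not bounded from below, none of its entries is zero. This property survives for variable coefficients. To express it we reverse the sign of the negative part in the test function, as is done for sign-changing elliptic problems in \cite{BCZ}.

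\begin{Proposition}
Let $X_*$ be a $C^1$ immersion of $\Sigma$, and put $\omega(u)=w^{1/2}du\wedge dX_*$. There are a linear operator $S$, bounded on $\mathfrak X$ and on $\mathfrak X^1$, and constants $c,C>0$ such that
\begin{equation}\label{G}
a[X_*](u,Su)\geq c\|u\|_1^2-C\|u\|^2-C\|\omega(u)\|^2\qquad(u\in\mathfrak X^1).
\end{equation}
\end{Proposition}

Proof. Take a boundary point and an adapted chart with (\ref{norm}). At the origin, $du\wedge dX_*=\lambda\,d\zeta_a\wedge dx_a$, whose components are those of $\lambda\operatorname{curl}\zeta$. We use (\ref{M1}), the equality $[S_0u]=[u]$ and the continuity of $DX_*$. They show that, for $u$ supported in a small neighborhood of the origin,
\begin{equation}\label{loc}
\int W''(DX_*)[Du,DS_0u]\,r^{1/2}dx\geq\frac14\lambda^{2p-2}[u]^2-C\|\omega(u)\|^2 .
\end{equation}
At an interior point the same holds without the weight and with $S_0=I$, since the last term of (\ref{qt}) does not appear.

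Cover $\Sigma$ by finitely many such neighborhoods, with the operators $S_j$. Choose smooth $\chi_j$ supported in them with $\sum\chi_j^2=1$, and put $S=\sum\chi_jS_j\chi_j$. Moving $\chi_j$ from the second argument to the first, we see that $a[X_*](u,\chi_jS_j\chi_ju)$ equals the left-hand side of (\ref{loc}) for $\chi_ju$, up to $O(\|u\|\|u\|_1)$. Moreover $\|\omega(\chi_ju)\|\leq\|\omega(u)\|+C\|u\|$ and $\|u\|_1^2\leq C\sum[\chi_ju]^2+C\|u\|^2$. Summation over $j$ and Young's inequality give (\ref{G}). $\square$

\section{A weighted estimate for the difference of two solutions}

The time weight below is of the convex type used for ill-posed evolution equations; cf.\ \cite{AgmonN}. The difficulty is to control the time derivative of the indefinite form $a_t$, and Proposition 5 does this.

\begin{Proposition}
Fix $\mu$, a $C^1$ immersion $X_*$ and $M,T>0$. There are $\delta_0,\tau_0,C>0$ and $0<t_0\leq T_0\leq T/2$ with the following property. Let $X,\tilde X$ have the regularity of Definition 1 and satisfy (\ref{E})(\ref{C}) on $[0,T]$ with the measure $\mu$. Suppose that $|DX_t|,|D\tilde X_t|\leq M$ and that $X(0),\tilde X(0)$ are within $\delta_0$ of $X_*$ in $C^1$. Then $\xi=\tilde X-X$ satisfies, for all $\tau\geq\tau_0$,
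\begin{equation}\label{Carl}
\int_0^{T_0}e^{-2\tau t}\|\xi\|_1^2\,dt\leq C\,\mathcal I,
\end{equation}
where
$$\mathcal I=\|\xi_t(0)\|^2+\|\xi(0)\|_1^2+\tau^2\|\xi(0)\|^2+e^{-2\tau t_0}.$$
\end{Proposition}

Proof. Let $T_0\leq1$ and $\eta=\delta_0+2MT_0\leq1$. On $[0,2T_0]$ both $DX$ and $D\tilde X$ are within $\eta$ of $DX_*$. Therefore
\begin{equation}\label{close}
|(a_t-a[X_*])(u,v)|\leq C\eta\|u\|_1\|v\|_1,\qquad|\dot a_t(u,u)|\leq CM\|u\|_1^2 .
\end{equation}
Take a smooth non-increasing $\chi(t)$ with $\chi=1$ on $[0,T_0]$ and $\chi=0$ near $2T_0$. For $\kappa\geq1$ put
$$\phi=\frac{1-e^{-\kappa t}}\kappa,\qquad m=\tau\dot\phi=\tau e^{-\kappa t},\qquad v=\chi e^{-\tau\phi}\xi,\qquad t_0=\phi(T_0).$$
Let $\tau\geq\tau_0:=\kappa e^{2\kappa T_0}$, so that $m\geq\kappa$. Below, the integrals are taken over $[0,2T_0]$ and the constants do not depend on $\kappa,\tau$.

Let $A:\mathfrak X^1\to(\mathfrak X^1)'$ be the operator of $a_t$. By (\ref{P1}),
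\begin{equation}\label{v}
\ddot v+2m\dot v+(m^2-\kappa m)v+Av=f:=e^{-\tau\phi}(2\dot\chi\xi_t+\ddot\chi\xi).
\end{equation}
By (\ref{C}) we have $|\xi_t|\leq2$, so $\int\|f\|^2\leq C(T_0)e^{-2\tau t_0}$. Since $\dot v\in L^\infty(\mathfrak X^1)$ and $\ddot v\in L^\infty((\mathfrak X^1)')$, we may test (\ref{v}) with $Sv$ and with $\dot v$.

{\it Step 1.} We integrate (\ref{P2}) in time and use that $\chi e^{-\tau\phi}$ is non-increasing. This gives
$$\|\omega(v(t))\|\leq C\eta\|v(t)\|_1+C\|\xi(0)\|_1+CM\int_0^t\|v\|_1\,dt',$$
and so $\int\|\omega(v)\|^2\leq C\eta^2\int\|v\|_1^2+C\|\xi(0)\|_1^2$. Here $C$ does not depend on $\delta_0,T_0$. We now fix $\delta_0,T_0$ so that $\eta$ is small. Then (\ref{G}) and (\ref{close}) yield
$$\frac c2\int\|v\|_1^2\leq\int a_t(v,Sv)+C\int\|v\|^2+C\mathcal I .$$
The operator $S$ is independent of $t$, so testing (\ref{v}) with $Sv$ gives
$$\int a_t(v,Sv)=(\dot v|Sv)\big|_{t=0}+\int(\dot v|S\dot v)-\int\big(2m\dot v+(m^2-\kappa m)v-f\,\big|\,Sv\big).$$
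As $S$ is bounded on $\mathfrak X$ and $\dot v(0)=\xi_t(0)-\tau\xi(0)$, we obtain
\begin{equation}\label{s1}
\int\|v\|_1^2\leq C_1\int\big(\|\dot v\|^2+m^2\|v\|^2\big)+C_1\mathcal I .
\end{equation}

{\it Step 2.} Put $E=\|\dot v\|^2+a_t(v,v)+(m^2-\kappa m)\|v\|^2$. Testing (\ref{v}) with $2\dot v$ gives
$$\dot E+4m\|\dot v\|^2+(2\kappa m^2-\kappa^2m)\|v\|^2=\dot a_t(v,v)+2(f|\dot v).$$
We do not need a sign of $E$, only $E(2T_0)=0$ and $E(0)\leq C\mathcal I$. Integrating, and using $m\geq\kappa\geq1$ and (\ref{close}), we find
\begin{equation}\label{s2}
\kappa\int\big(\|\dot v\|^2+m^2\|v\|^2\big)\leq C_2\int\|v\|_1^2+C_2\mathcal I .
\end{equation}

Choose $\kappa\geq2C_1C_2$. Then (\ref{s1})(\ref{s2}) give $\int\|v\|_1^2\leq C\mathcal I$. Since $\phi(t)\leq t$, this implies (\ref{Carl}). $\square$

\section{Framework to apply the Baire theorem}

We shall find data without a solution by a category argument, as H. Lewy \cite{Lewy} did for a linear equation. For an integer $M\geq2$, let $\mathfrak F_M\subset\mathfrak D$ consist of the data which have a solution on $[0,1/M]$ with
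$$\|X\|_{C^{1,1/M}}\leq M,\qquad|DX_t|\leq M,\qquad|DX\,h|\geq|h|/M\quad(h\in T\Sigma).$$
A datum has a solution on some interval if and only if it belongs to $\bigcup_M\mathfrak F_M$.

\begin{Proposition}
$\mathfrak F_M$ is closed in $\mathfrak D$.
\end{Proposition}

Proof. If data in $\mathfrak F_M$ converge in $\mathfrak D$, their densities $\rho$ converge locally uniformly in the interior. A subsequence of the solutions converges in $C^1$ by the Arzel\`a--Ascoli theorem. The bounds, the constraints and the distributional equation pass to the limit. $\square$\\

Next we need perturbations of a datum which keep (A1) and do not change $\mu$. Fix $s>2$, a datum $(X_0,V_0)$ and an adapted boundary chart. Let $B=\{|x|\leq r_0,\ r\geq0\}$ be so small that $V_0\neq0$ on $B$. Let $\mathfrak E_s$ be the Banach space of smooth $\R^n$-valued functions $\psi$ on $\{r\geq0\}$ which are supported in $B$ and have a finite norm
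$$\sup_{\alpha,x}\ |\partial^\alpha\psi(x)|/(|\alpha|!)^s .$$
For $\psi$ in a small open ball $\mathfrak U$ about $0$ in $\mathfrak E_s$ we put, on $B$,
\begin{equation}\label{data}
X^\psi=X_0+\psi,\qquad V^\psi=\sqrt{1-r\det g^\psi}\ \frac{N^\psi V_0}{|N^\psi V_0|} .
\end{equation}
Here $g^\psi$ is the metric of $X^\psi$, and $N^\psi$ is the orthogonal projection onto its normal space. Where $D\psi=0$ we have $V^\psi=V_0$, so we extend (\ref{data}) by $(X_0,V_0)$ outside $B$. Since $1-|V^\psi|^2=r\det g^\psi$, the pair $\mathbf d(\psi)=(X^\psi,V^\psi)$ is a datum with the same measure $\mu$. The map $\mathbf d:\mathfrak U\to\mathfrak D$ is continuous.

\begin{Proposition}
Let $\psi_0\in\mathfrak U$ and $\mathbf d(\psi_0)\in\mathfrak F_M$. There is a family $\psi_\eps$ which tends to $\psi_0$ in $\mathfrak E_s$ as $\eps\to+0$, such that $\mathbf d(\psi_\eps)\notin\mathfrak F_M$ for all small $\eps>0$.
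\end{Proposition}

Proof. Put $X_*=X^{\psi_0}$ and arrange (\ref{norm}). This linear change of the chart only affects the constants below.

{\it Step 1. A decaying test function.} Let $\varphi(k)\not\equiv0$ be smooth, real, even and supported in $1\leq|k|\leq2$. Put $\Gamma=\lambda^{p-1}/\sqrt2$ and
$$\Psi=(\nabla_xh,0),\qquad h(t,y,r)=\int\varphi(k)\exp\big(ik\cdot y-|k|r-\Gamma t|k|^{1/2}\big)dk .$$
For $t,r\geq0$ and every $J$, the function $\Psi$ and each of its derivatives are
\begin{equation}\label{decay}
O\big((1+t+|x|)^{-J}e^{-\Gamma t/2}\big).
\end{equation}
The rescaled function $\Psi_\eps(t,x)=\Psi(t/\eps,x/\eps^2)$ lies in the range of $\Pi$. By (\ref{M2}) it satisfies, on the half-space,
\begin{equation}\label{exact}
(u|\partial_t^2\Psi_\eps)+\lambda^{2p-2}q(u,\Psi_\eps)=0\qquad(u\in\mathfrak X^1).
\end{equation}

{\it Step 2. The perturbation.} The component $\partial_t\Psi_p(0,\cdot)$ is not identically zero. Functions with compactly supported Fourier transform are dense in the Schwartz space of $\R^p$. So there is a real such function $\beta$ with
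$$c_1:=\int_{r>0}\beta\,\partial_t\Psi_p(0,x)\,r^{-1/2}dx\neq0 .$$
Take a $G^2$ cut-off $\chi_0$ supported in $B$ and equal to $1$ near the origin, and a number $\theta$ with $2/s<\theta<1$. Let $\mathbf e_p$ be the $p$-th unit vector of $\R^n$, and put
$$\psi_\eps=\psi_0+f_\eps\mathbf e_p,\qquad f_\eps(x)=\delta\,\chi_0(x)\beta(x/\eps^2),\qquad\delta=\exp(-\eps^{-\theta}).$$
The derivatives of $\beta(x/\eps^2)$ of order $i$ are bounded by $C(C\eps^{-2})^i$. The Leibniz rule gives
$$\|\psi_\eps-\psi_0\|_{\mathfrak E_s}\leq C\delta\sum_j\frac{C^j}{(j!)^{s-2}}\cdot\sup_i\frac{(C\eps^{-2})^i}{(i!)^s}\leq C\delta\exp(C\eps^{-2/s})\to0 .$$

Suppose that $\mathbf d(\psi_\eps)\in\mathfrak F_M$ along a sequence $\eps\to0$. Let $\xi$ be the solution with the datum $\mathbf d(\psi_\eps)$ minus the solution with the datum $\mathbf d(\psi_0)$. Then $\xi(0)=f_\eps\mathbf e_p$, and we claim that
\begin{equation}\label{vel}
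|\xi_t(0,x)|\leq C|x||Df_\eps(x)| .
\end{equation}
The square root in (\ref{data}) changes by $O(r|Df_\eps|)$. Since $\mathbf e_p=\lambda^{-1}\partial_rX_*(x)+O(|x|)$, the matrix $DX^{\psi_\eps}$ differs by $O(|x||Df_\eps|)$ from $DX_*+\lambda^{-1}\partial_rX_*\otimes Df_\eps$. The latter matrix has the same range as $DX_*$. So the normal projection changes by $O(|x||Df_\eps|)$, and (\ref{vel}) follows.

Put $\Theta=\eps^{p-1/2}$. The dilation by $\eps^2$ multiplies $\mu$ by $\Theta^2$, and hence
$$\|\xi(0)\|+\|\xi_t(0)\|+\eps\|\xi(0)\|_1\leq C\delta\Theta .$$
For small $\eps$ we may apply Proposition 6 with $\tau=\Gamma/(4\eps)$. It gives, with some $c_2>0$,
\begin{equation}\label{apr}
\Big(\int_0^{T_0}e^{-\Gamma t/(2\eps)}\|\xi\|_1^2\,dt\Big)^{1/2}\leq C\big(\delta\Theta\eps^{-1}+e^{-c_2/\eps}\big).
\end{equation}

{\it Step 3. The contradiction.} Let $\chi_1(t,x)$ be a smooth cut-off which is $1$ near $(0,0)$ and is supported in the chart and in $t<T_0$. Put $\Phi=\chi_1\Psi_\eps$. Two integrations by parts in (\ref{P1}) give
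\begin{equation}\label{green}
(\xi_t|\Phi)\big|_{t=0}-(\xi|\Phi_t)\big|_{t=0}=\int_0^{T_0}\Big((\xi|\Phi_{tt})+a_t(\xi,\Phi)\Big)dt .
\end{equation}
The first term on the left is $O(\delta\Theta^2)$, and $(\xi|\Phi_t)|_{t=0}=\delta\Theta^2\eps^{-1}(c_1+o(1))$.

From the integrand on the right we subtract (\ref{exact}) with $u=\chi_1\xi$. Two kinds of terms remain. Those with a derivative of $\chi_1$ are supported away from $(0,0)$, where (\ref{decay}) gains any power of $\eps$. The others contain the difference of the coefficients of $a_t$ and $\lambda^{2p-2}q$, which is at most
$$C(t+|x|+\delta\eps^{-2})\leq C\eps\,(1+t/\eps+|x|/\eps^2).$$
This factor $\eps$ compensates the factor $\eps^{-1}$ in $r^{1/2}D\Psi_\eps$. By (\ref{decay}) we conclude that
$$|(\xi|\Phi_{tt})+a_t(\xi,\Phi)|\leq C\,\Theta\,e^{-\Gamma t/(2\eps)}\|\xi(t)\|_1 .$$
The Schwarz inequality and (\ref{apr}) now turn (\ref{green}) into
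$$\delta\Theta^2\eps^{-1}\big(|c_1|-o(1)\big)\leq C\eps^{1/2}\,\Theta\,\big(\delta\Theta\eps^{-1}+e^{-c_2/\eps}\big).$$
For small $\eps$ this implies $\delta\leq C\Theta^{-1}e^{-c_2/\eps}$. That is false, because $\delta=\exp(-\eps^{-\theta})$ with $\theta<1$. $\square$

\section{Main conclusion}

We can now state the results on uniqueness and non-existence. Assumptions (A0)(A1) are in force.

\begin{Theorem}
Two solutions on $[0,T]$ with the same datum coincide.
\end{Theorem}

Proof. Let $[0,t_1]$ be the largest interval on which the two pairs $(X,X_t)$ agree, and suppose $t_1<T$. Apply Proposition 6 from the time $t_1$, with $X_*=X(t_1)$. After translating $t_1$ to $0$ it reads
$$\int_0^{T_0}e^{2\tau(t_0-t)}\|\xi\|_1^2\,dt\leq C\qquad(\tau\geq\tau_0).$$
Letting $\tau\to\infty$ we get $\xi=0$ on $[0,t_0]$, contrary to the choice of $t_1$. $\square$

\begin{Theorem}
(i) The data which have a solution on $[0,T]$ for some $T>0$ form a meagre subset of $\mathfrak D$. The data which have no solution on any such interval form a dense $G_\delta$ set.

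(ii) Let $s>2$, let $(X_0,V_0)$ be a datum of class $G^s$, and let $O$ be a neighborhood of a point of $\partial\Sigma$. There is a sequence of data of class $G^s$, with a common Gevrey constant, which agree with $(X_0,V_0)$ outside $O$, converge to it in $\mathfrak D$, and have no solution on any interval $[0,T]$, $T>0$.
\end{Theorem}

Proof. (i) By Proposition 8 with $\psi_0=0$, no point of $\mathfrak F_M$ is an interior point. By Proposition 7 the set $\bigcup_M\mathfrak F_M$ is a countable union of closed nowhere dense subsets of the Baire space $\mathfrak D$.

(ii) Choose $B\subset O$ in an adapted chart of class $G^s$. By (\ref{data}), the data $\mathbf d(\psi)$ with small $\psi\in\mathfrak U$ are of class $G^s$ with a common constant. By Propositions 7 and 8, each $\mathbf d^{-1}(\mathfrak F_M)$ is closed and nowhere dense in $\mathfrak U$. The Baire theorem gives a sequence $\psi\to0$ which avoids all these sets. $\square$\\

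By Proposition 1, the data of Theorem 2 launch no $C^3$ motion in any system of labels. In particular, an arbitrarily small smooth change of the rotating membrane of Section 3, near one point of its edge, can leave it without any classical evolution. The theorem makes no assertion about generalized solutions rougher than those of Definition 1.

\section{Cauchy problems in the Gevrey class $2$}

The restriction $s>2$ in Theorem 2 cannot be relaxed.

\begin{Theorem}
Every datum of class $G^2$, and so every datum of class $G^s$ with $1\leq s\leq2$, has a unique solution on some interval $[0,T]$, and $X\in C^\infty([0,T]\times\Sigma)$. If data of class $G^2$ with a common Gevrey constant converge in $\mathfrak D$, then their solutions exist on a common interval and converge there in $C^\infty$.
\end{Theorem}

Proof. Since $N=1$, Makino's radial variable turns the edge into the fixed set of a reflection of a closed manifold. There we adjoin the minors of $DX$ as unknowns, as in polyconvex elastodynamics \cite{DST}. The resulting system is weakly hyperbolic, and the use of Gevrey classes for such systems goes back to \cite{LerayO}. We estimate it in Fourier norms of the kind used in \cite{LevermoreO}.

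{\it Step 1. The double.} By (A1),
$$\hat\Sigma=\{(x,z)\in\Sigma\times\R\ |\ z^2=w(x)\}\subset\R^{\ell+1}$$
is a smooth closed manifold, with the coordinates $(y,z)$ near $z=0$. Let $\Omega$ be the volume form of the metric of $X_0$, and $\pi$ its dual $p$-vector field on $\Sigma$. Then $\hat\Omega=\Omega/z$ is a smooth volume form on $\hat\Sigma$, which gives the measure $\mu$ on each half. A vector $Y$ of $\Sigma$ lifts to $Y+(Yw)(2z)^{-1}\partial_z$. So the $p$-vector field dual to $\hat\Omega$ is
\begin{equation}\label{pi}
\hat\pi=z\pi+\frac12\,\partial_z\wedge\iota_{dw}\pi .
\end{equation}

A $G^2$ function on a half-space extends across the boundary as a $G^2$ function, with a Gevrey constant controlled by the original one \cite{Bruna}. Using this and a partition of unity, we extend $X_0$, $V_0$, $\pi$ and $\iota_{dw}\pi$ to compactly supported $G^2$ fields on $\R^\ell$. We multiply (\ref{pi}) by an even $G^2$ cut-off in $z$ which is $1$ for $|z|\leq1$, and regard everything as defined on a large torus $\mathbb T^{\ell+1}$. Under $z\mapsto-z$ the data are even and $\hat\pi$ is odd.

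For $I=(i_1<\dots<i_p)$ put $M_I(X)=\hat\pi(dX^{i_1},\dots,dX^{i_p})$. Its derivative in a direction $u$ is $\sum_iY_{Ii}u^i$, where the $Y_{Ii}$ are vector fields. Their coefficients are polynomials in $DX$ with $G^2$ coefficients. Along $\hat\Sigma$ these fields are tangent and depend only on $X|_{\hat\Sigma}$. They are divergence free on $\hat\Sigma$, since $\iota_{Y_{Ii}}\hat\Omega$ is zero or, up to the sign, a product of the closed forms $dX^j$.

By the Cauchy--Binet formula, $\sum_IM_I^2=\rho^{-2}\det g$ on $\hat\Sigma$. The equation (\ref{E}) is the Euler--Lagrange equation of $\frac12\iint(|X_t|^2-\rho^{-2}\det g)\,d\mu dt$. On $\hat\Sigma\cap\{z>0\}$ it therefore reads
\begin{equation}\label{double}
X^i_{tt}=\sum_IY_{Ii}M_I(X).
\end{equation}

{\it Step 2. Solution on the torus.} Consider
$$X_t=V,\qquad V^i_t=\sum_IY_{Ii}P_I,\qquad\partial_tP_I=\sum_iY_{Ii}V^i,$$
with the initial values $(X_0,V_0,M_I(X_0))$. For a smooth solution $\partial_t(P_I-M_I(X))=0$, so (\ref{double}) holds. With $U=(V,P)$ the system has the form
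\begin{equation}\label{sym}
X_t=V,\qquad U_t=A^j\partial_jU,
\end{equation}
where the $A^j$ are symmetric matrices, polynomial in $DX$ with $G^2$ coefficients.

Put $\Lambda=(1-\Delta)^{1/2}$ and
$$|f|_\sigma=\|\Lambda^\sigma e^{R(t)\Lambda^{1/2}}f\|_{L^2(\mathbb T^{\ell+1})},\qquad R(t)=R_0-Lt .$$
The Fourier coefficients of a $G^2$ function are $O(e^{-c|k|^{1/2}})$ for some $c>0$. So we can fix $R_0\in(0,1]$ such that all these norms of the data and of the coefficients are finite. With $m=\ell+4$ put
$$\mathcal E=|U|_m^2+|X|_{m+1/2}^2,\qquad\mathcal D=|U|_{m+1/4}^2+|X|_{m+3/4}^2 .$$
Denote by $\langle\cdot,\cdot\rangle_\sigma$ the inner product of $|\cdot|_\sigma$. Then (\ref{sym}) gives
$$\frac12\frac{d\mathcal E}{dt}=-L\mathcal D+\langle X,V\rangle_{m+1/2}+\langle A^j\partial_jU,U\rangle_m .$$
The second term is at most $|X|_{m+3/4}|V|_{m+1/4}\leq\mathcal D$. In the Appendix we prove that
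\begin{equation}\label{comm}
|\langle A^j\partial_jU,U\rangle_m|\leq C(\mathcal E)\,\mathcal D\qquad(0\leq R\leq R_0),
\end{equation}
with a continuous increasing function $C(\cdot)$. Choose $L>1+C(\mathcal E(0))$. Then $\mathcal E$ does not increase on $[0,T]$, where $T=R_0/(2L)$.

The same computation holds for the ordinary differential equations obtained by projecting the data and the right-hand side of (\ref{sym}) onto the frequencies $|k|\leq K$. Their solutions thus exist on $[0,T]$. They are bounded, with their time derivatives, in every Sobolev space. By uniqueness for ordinary differential equations, $X,V$ are even in $z$ and $P$ is odd. A subsequence converges as $K\to\infty$ to a smooth solution of (\ref{sym}) with the same parity.

{\it Step 3. Return to $\Sigma$.} By \cite{Whitney}, $X(t,x,z)=\check X(t,x,z^2)$ for $|z|\leq1$, with smooth $\check X$. The $C^j$ norm of $\check X$ is controlled by the $C^{2j}$ norm of $X$. Hence $\check X(t,x,w(x))$ is smooth on $[0,T]\times\Sigma$ and solves (\ref{E}). We call it $X$ again. After a decrease of $T$, each $X(t,\cdot)$ is an immersion.

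It remains to check (\ref{C}). Put
$$K_a=X_t\cdot\partial_aX,\qquad H=\frac12\big(|X_t|^2+\rho^{-2}\det g-1\big).$$
The scalar products of (\ref{E}) with $\partial_aX$ and with $X_t$ give
$$\partial_tK_a=\partial_aH,\qquad\rho\,\partial_tH=\partial_a\big(\rho^{-1}(\det g)g^{ab}K_b\big).$$
Since $\rho^{-1}$ vanishes on the edge, the quantity
$$Q=\int_\Sigma\big(H^2+\rho^{-2}(\det g)g^{ab}K_aK_b\big)d\mu$$
satisfies $dQ/dt\leq CQ$. As $Q(0)=0$, the constraints hold on $[0,T]$.

Uniqueness is Theorem 1. For a convergent sequence of data with a common Gevrey constant, the time $T$ and the bounds above are uniform. Every subsequence of the solutions then has a subsequence which converges in $C^\infty$ to a solution with the limit datum. By Theorem 1 the whole sequence converges. $\square$\\

{\bf Remark.} The data of class $G^2$ are dense in $\mathfrak D$. To see this, approximate $X_0,V_0$ by polynomials, project the velocity onto the new normal space, and multiply it by a $G^2$ function close to $1$ which restores $|V|=1$ on the edge. Thus the smooth data which have a solution form a set that is both dense and meagre.\\

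{\bf\Large Appendix}\\

We prove (\ref{comm}). Write $\langle k\rangle=(1+|k|^2)^{1/2}$, $E(k)=\exp(R\langle k\rangle^{1/2})$ and $\theta(k)=\langle k\rangle^mE(k)$, where $0\leq R\leq1$. Put $m_0=m-1$. Since $m_0>\frac{\ell+1}2+1$, we have
$$\sum_k\langle k\rangle E(k)|\hat f(k)|\leq C|f|_{m_0}.$$
Together with $E(j+l)\leq E(j)E(l)$ and Young's inequality for convolutions, this gives
$$|fg|_\sigma\leq C\big(|f|_\sigma|g|_{m_0}+|f|_{m_0}|g|_\sigma\big)\qquad(\sigma\geq0).$$
The matrices $A=(A^j)$ are polynomial in $DX$, and $|DX|_{m_0}\leq\mathcal E^{1/2}$. Hence
$$|A|_{m_0}\leq C(\mathcal E),\qquad|A|_{m-1/4}\leq C(\mathcal E)\big(1+|X|_{m+3/4}\big).$$

For $k=j+l$ we claim that
$$|\theta(k)-\theta(l)|\,|l|\leq C\,E(j)E(l)\,\langle k\rangle^{1/4}\Big(\langle j\rangle\langle l\rangle^{m+1/4}+\langle j\rangle^{m-1/4}\langle l\rangle\Big).$$
Suppose first $\langle j\rangle\leq\langle l\rangle/2$. On the segment from $l$ to $k$ the weight $\langle\cdot\rangle$ is comparable to $\langle l\rangle$, and $|\nabla\theta|\leq C\langle l\rangle^{m-1/2}E(j)E(l)$. The mean value theorem gives the claim. In the remaining case $\langle k\rangle,\langle l\rangle\leq3\langle j\rangle$, and the claim follows from
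$$\langle k\rangle^m|l|\leq C\langle k\rangle^{1/4}\langle j\rangle^{m-1/4}\langle l\rangle,\qquad\langle l\rangle^m|l|\leq C\langle j\rangle\langle l\rangle^{m+1/4}.$$

Regard $\theta$ as a Fourier multiplier. By the claim and Young's inequality,
$$\big|\big([\theta,A^j]\partial_jU,\theta U\big)_{L^2}\big|\leq C\big(|A|_{m_0}|U|_{m+1/4}+|A|_{m-1/4}|U|_{m_0}\big)|U|_{m+1/4}\leq C(\mathcal E)\mathcal D .$$
Since the $A^j$ are symmetric, an integration by parts gives
$$\big|\big(A^j\partial_j\theta U,\theta U\big)_{L^2}\big|\leq C\|DA\|_{L^\infty}|U|_m^2\leq C(\mathcal E)\mathcal D .$$
The sum of these two bounds is (\ref{comm}). $\square$

\begin{thebibliography}{99}

\bibitem{AgmonN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, Comm. Pure Appl. Math., 20 (1967), 207--229.

\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, The time-like minimal surface equation in Minkowski space: low regularity solutions, Invent. Math., 235 (2024), 745--891.

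\bibitem{AAR} P. T. Allen, L. Andersson and A. Restuccia, Local well-posedness for membranes in the light cone gauge, Comm. Math. Phys., 301 (2011), 383--410.

\bibitem{BCZ} A.-S. Bonnet-Ben Dhia, P. Ciarlet Jr. and C. M. Zw\"olf, Time harmonic wave diffraction problems in materials with sign-shifting coefficients, J. Comput. Appl. Math., 234 (2010), 1912--1919.

\bibitem{BordemannH} M. Bordemann and J. Hoppe, The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics, Phys. Lett. B, 317 (1993), 315--320.

\bibitem{Bruna} J. Bruna, An extension theorem of Whitney type for non quasi-analytic classes of functions, J. London Math. Soc. (2), 22 (1980), 495--505.

\bibitem{CapovillaG} R. Capovilla and J. Guven, Extended objects with edges, Phys. Rev. D, 55 (1997), 2388--2393.

\bibitem{CollinsT} P. A. Collins and R. W. Tucker, Classical and quantum mechanics of free relativistic membranes, Nucl. Phys. B, 112 (1976), 150--176.

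\bibitem{CoutandS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, Arch. Ration. Mech. Anal., 206 (2012), 515--616.

\bibitem{DST} S. Demoulini, D. M. A. Stuart and A. E. Tzavaras, A variational approximation scheme for three-dimensional elastodynamics with polyconvex energy, Arch. Ration. Mech. Anal., 157 (2001), 325--344.

\bibitem{DIT} M. M. Disconzi, M. Ifrim and D. Tataru, The relativistic Euler equations with a physical vacuum boundary: Hadamard local well-posedness, rough solutions, and continuation criterion, Arch. Ration. Mech. Anal., 245 (2022), 127--182.

\bibitem{Ebin} D. G. Ebin, The equations of motion of a perfect fluid with free boundary are not well posed, Comm. Partial Differential Equations, 12 (1987), 1175--1201.

\bibitem{GGRT} P. Goddard, J. Goldstone, C. Rebbi and C. B. Thorn, Quantum dynamics of a massless relativistic string, Nucl. Phys. B, 56 (1973), 109--135.

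\bibitem{HaoL} C. Hao and T. Luo, Ill-posedness of free boundary problem of the incompressible ideal MHD, Comm. Math. Phys., 376 (2020), 259--286.

\bibitem{Hoppe} J. Hoppe, Some classical solutions of relativistic membrane equations in 4 space-time dimensions, Phys. Lett. B, 329 (1994), 10--14.

\bibitem{JangM} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math., 68 (2015), 61--111.

\bibitem{KikkawaY} K. Kikkawa and M. Yamasaki, Can the membrane be a unification model?, Prog. Theor. Phys., 76 (1986), 1379--1389.

\bibitem{Lamb} H. Lamb, Hydrodynamics, 6th ed., Cambridge University Press, 1932.

\bibitem{LerayO} J. Leray and Y. Ohya, \'Equations et syst\`emes non-lin\'eaires, hyperboliques non-stricts, Math. Ann., 170 (1967), 167--205.

\bibitem{LevermoreO} C. D. Levermore and M. Oliver, Analyticity of solutions for a generalized Euler equation, J. Differential Equations, 133 (1997), 321--339.

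\bibitem{Lewy} H. Lewy, An example of a smooth linear partial differential equation without solution, Ann. of Math., 66 (1957), 155--158.

\bibitem{Makino} T. Makino, On spherically symmetric solutions of the Einstein--Euler equations, Kyoto J. Math., 56 (2016), 243--282.

\bibitem{Milbredt} O. Milbredt, The Cauchy Problem for Membranes, Dissertation, arXiv:0807.2539.

\bibitem{Whitney} H. Whitney, Differentiable even functions, Duke Math. J., 10 (1943), 159--160.

\end{thebibliography}

\end{document}
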